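\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ii}{\mathbf i}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}

\title{Inner faithful Hadamard representations in every order $N\geq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16T05, 46L37, 05B20}

\begin{document}

\begin{abstract}
We give a graded form of the Tannakian criterion for inner faithfulness, for representations of the quantum permutation algebra $A_s(N)$. It is compatible with reduction modulo a prime and with first order deformation. We use it to show that for every $N\geq 6$ there is a complex Hadamard matrix of order $N$ whose Hopf image is the whole of $A_s(N)$. No such matrix exists for $N=3,4,5$. We also show that $A_s(N)$ has an inner faithful representation of dimension $2$ for every $N\geq 4$.
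\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to make the Tannakian description of Hopf images effective in the case that motivated it, that of complex Hadamard matrices.

Recall from Banica and Bichon \cite{bb} that a representation $\pi$ of a Hopf algebra is \textsl{inner faithful} if its kernel contains no non-zero Hopf ideal, that is, if its Hopf image is the whole Hopf algebra. The theory in \cite{bb} leads up to a Tannakian criterion. For Wang's quantum permutation algebra $A_s(N)$, with fundamental comodule $V=\C^N$, it says that a $*$-representation $\pi$ is inner faithful if and only if, for every $k$, each vector of $V^{\otimes k}$ fixed by $\pi$ is coinvariant (\cite{bb}, Theorem 8.7). This is an infinite list of conditions, of exponentially growing size.

A complex Hadamard matrix is a matrix $H\in M_N(\C)$ with entries of modulus one and pairwise orthogonal rows $H_i$. It defines a $*$-representation
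$$\pi_H:A_s(N)\longrightarrow M_N(\C),\qquad u_{ij}\longmapsto \pr(H_i/H_j),$$
where the quotient is taken entrywise and $\pr(v)$ is the orthogonal projection onto $\C v$. We say that $H$ is \textsl{inner faithful} if $\pi_H$ is. This means that the spin model subfactor of $H$ has Temperley--Lieb standard invariant, see \cite{bbs}. Our main result determines the orders in which this can happen.

\begin{theorem}\label{main}
Let $N\geq 3$. There exists an inner faithful complex Hadamard matrix of order $N$ if and only if $N\geq 6$.
\end{theorem}

The first examples with $N\geq 6$ were found very recently by Bisch and Nicoar\u a \cite{bn1,bn2}. They treat most of Petrescu's family of order $7$, generic members of two families of order $6$, and the following classes in order $N>4$:
\begin{enumerate}
\item real matrices with $N\equiv 4 \pmod 8$, matrices over $\mathbb Q(i)$ with $N\equiv 2\pmod 4$, and matrices of cube roots of unity with $3\mid N$, $9\nmid N$;
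\item matrices congruent to $J-2I$ modulo an odd prime.
\end{enumerate}
The idea of using congruences is theirs. Such criteria need a supply of matrices with special arithmetic in the given order, and none of these classes contains an order $2^r$.

Brannan, Chirvasitu and Freslon \cite{bcf} had earlier found finite-dimensional inner faithful representations of $A_s(N)$ for $N\leq 5$ and $N\geq 10$. In the same range they proved the conjecture of Banica and Nechita \cite{bne} that the universal flat matrix model is inner faithful. Theorem \ref{main} gives the remaining cases.

The guiding idea is to collect all the Tannakian conditions into one statement about the graded algebra
$$E(N)=\C\langle e_1,\ldots,e_N\rangle/(e_1^2,\ldots,e_N^2,\ e_1+\cdots+e_N),$$
namely that $\pi$ fixes only the scalars. This algebra has a monomial basis over $\Z$, so fixed elements survive degeneration and can be studied through their leading terms. In favourable cases a single identity in degree $2$ then replaces the infinite list (Theorem \ref{finite}). The step that gives all orders is Theorem \ref{mult}: from one non-real inner faithful matrix of order $n\geq 6$ we construct one of order $mn$, for every $m$.

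The paper is organized as follows. In Section 2 we study $E(N)$ and obtain the criteria. Section 3 treats the prime orders and the orders $6,9,10,15,25$ by congruences. In Section 4 we treat the order $8$, and construct inner faithful representations of dimension $2$. Section 5 deals with composite orders, and the proof of Theorem \ref{main} is completed in Section 6.

\medskip

\noindent\textbf{Notations and conventions.}
A \textsl{magic matrix} is a square matrix each of whose rows and columns consists of pairwise orthogonal idempotents with sum $1$. The Hopf $*$-algebra $A_s(N)$ of the quantum group $S_N^+$ is generated by the entries of the universal magic matrix of projections $(u_{ij})$. It is cosemisimple, and coacts on $V$ by $e_j\mapsto\sum_i e_i\otimes u_{ij}$. Since $S^2=\mathrm{id}$, the two notions of inner faithfulness in \cite{bb}, Remark 2.15, agree.

A magic matrix $P$ with entries in $\End(U)$ gives, for each comodule $X$, a map $\alpha_P:X\to X\otimes\End(U)$. We say that $f\in X$ is \textsl{fixed} if $\alpha_P(f)=f\otimes 1$. We write $\one$ and $J$ for the all-one vector and matrix, and $[\,\cdot\,]$ for the indicator of a condition. Tensors in $V^{\otimes k}$ are viewed as functions of $k$ indices. For a partition $p$ of $\{1,\ldots,k\}$, the tensor $\delta_p$ is the indicator of the words that are constant on the blocks of $p$.

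\section{A graded form of Tannaka duality}

In this section we reformulate the criterion of \cite{bb}, and derive two sufficient conditions for inner faithfulness. We use the following standard facts, for $N\geq4$ (see \cite{ba,bc}).
\begin{enumerate}
\item[(F1)] The $\delta_p$, with $p$ noncrossing, form a basis of the coinvariants of $V^{\otimes k}$. The comodule endomorphisms of $V^{\otimes k}$ are spanned by the noncrossing partitions of two rows of $k$ points.
\item[(F2)] The simple comodules are $V_0=\C,V_1,V_2,\ldots$, with $V\simeq V_0\oplus V_1$ and $V_1\otimes V_k\simeq V_{k-1}\oplus V_k\oplus V_{k+1}$ for $k\geq1$.
\end{enumerate}

\subsection{The algebra of simple comodules}
The algebra $E=E(N)$ is graded, with components $E_k$. We write $E(N;R)$ for the algebra with the same presentation over a commutative ring $R$. For any magic matrix $P$ over $R$, the formula $\alpha_P(e_j)=\sum_ie_i\otimes P_{ij}$ respects the relations and so defines an algebra map. In particular $E$ is an $A_s(N)$-comodule algebra.

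The algebra $E$ is a corner of the preprojective algebra of a star-shaped quiver. The link between preprojective algebras and Temperley--Lieb theory is known \cite{mov}, and Lemma \ref{centre} below is an analogue of the triviality of their centre in the wild case \cite{ceg}. We prove what we need directly.

\begin{proposition}\label{crit}
Let $N\geq4$. We have $E_k\simeq V_k$ for all $k$. A $*$-representation of $A_s(N)$ is inner faithful if and only if it fixes no non-zero element of $E_k$ for any $k\geq1$.
\end{proposition}

\begin{proof}
The kernel of $V^{\otimes k}\to E_k$ is the sum of the images of the comodule maps $V^{\otimes(k-1)}\to V^{\otimes k}$ that insert $\sum e_i$ or double a letter. Hence $E_k$ contains $V_k$. A noncrossing two-row partition other than the identity has, in its output row, a singleton block or two neighbours in the same block. Its image therefore lies in this kernel. By (F1), $E_k$ has only scalar endomorphisms, so $E_k\simeq V_k$.

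Now $V^{\otimes k}$ is a direct sum of comodules $E_l$. The second assertion follows from Corollary 8.3 and Theorem 8.7 of \cite{bb}.
\end{proof}

By (F2), the Hilbert series $h_N$ of $E(N)$ satisfies
\begin{equation}\label{hilb}
h_N(x)^{-1}=1+x-\frac{Nx}{1+x}.
\end{equation}

\subsection{A monomial basis}
Put $a=e_1$, $b=e_3$, $z=e_1+e_2$. We order the words in the letters $a>b>z>e_5>\cdots>e_N$ by length, then lexicographically. A word is \textbf{normal} if it has no subword $aa$, $bb$, $az$, $bz$ or $e_ie_i$.

\begin{lemma}\label{basis}
For $N\geq5$, the normal words form a basis of $E(N;R)$, for any $R$.
\end{lemma}

\begin{proof}
Let $y=e_3+e_4=-z-e_5-\cdots-e_N$. In the new letters the relations are $a^2$, $b^2$, $e_i^2$ $(i\geq5)$, and $r=cw+wc-w^2$ for $(c,w)=(a,z)$ and $(b,y)$. Their leading words are the excluded ones, with coefficients $\pm1$. Apart from cubes, the only overlaps are $aaz$ and $bbz$. They are resolved by the identity
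$$cr-c^2w=rc-wc^2-rw+wr,$$
since the terms on the right, and the terms $b^2e_i$, are multiples of relations involving only words smaller than $ccz$. We conclude by the diamond lemma \cite{be}.
\end{proof}

\begin{lemma}\label{centre}
Let $N\geq6$, let $\kappa$ be a field, and let $f\in E(N;\kappa)$ be homogeneous of positive degree. If there is $\mu\in\kappa^\times$ such that $(e_i-e_j)f=\mu f(e_i-e_j)$ for all $i,j$, then $f=0$.
\end{lemma}

\begin{proof}
Suppose that $f\neq0$, with leading word $w$. Choose $c\in\{a,b\}$ different from the last letter of $w$. The elements $a-e_N$, $b-e_N$, $z-2e_N$, $e_5-e_N$ are sums of differences $e_i-e_j$. Multiplying them, we obtain elements with leading words $v=ce_5z$ and $v'=ce_5zz$ that commute with $f$ up to non-zero scalars.

The words $vw$, $wv$, $v'w$, $wv'$ are normal, so they are the leading words of the corresponding products. Hence $vw=wv$ and $v'w=wv'$ as words. Since $v$ and $v'$ are not proper powers, $w$ is a positive power of each of them. This is impossible, because $zz$ occurs in $v'$ and in no power of $v$.
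\end{proof}

\subsection{Reduction and deformation}
The first criterion involves only finitely many equations.

\begin{theorem}\label{finite}
Let $N\geq6$. Let $\OO$ be the localization of the ring of integers of a number field $L\subset\C$ at a prime $\pp$, with residue field $\kappa$. Let $\pi$ be a $*$-representation of $A_s(N)$ on $\C^d$ such that the $P_{ij}=\pi(u_{ij})$ preserve an $\OO$-lattice $\Lambda\subset L^d$ of rank $d$. Suppose that there are $\lambda\in\kappa^\times$ and a linear map $\iota:\Lambda/\pp\Lambda\to E(N;\kappa)_1$, whose image contains all $e_i-e_j$, such that
\begin{equation}\label{inner}
\sum_i\iota(P_{ij}v)\,e_i=\lambda\, e_j\,\iota(v)\qquad\text{for all } j,v.
\end{equation}
Then $\pi$ is inner faithful.
\end{theorem}

\begin{proof}
Suppose not. By Proposition \ref{crit} there is a non-zero fixed element of some degree $k\geq1$, and we may take it with coefficients in $L$. By Lemma \ref{basis} we can rescale it and reduce it modulo $\pp$, obtaining a non-zero fixed element $f\in E(N;\kappa)_k$.

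Let $M=E(N;\kappa)\otimes\Lambda/\pp\Lambda$, and define $\nu:M\to E(N;\kappa)$ by $\nu(x\otimes v)=\iota(v)x$. Equation \eqref{inner} says that $\nu(\alpha_P(e_j)X)=\lambda e_j\nu(X)$ for $X\in M$. Therefore
$$\iota(v)f=\nu(f\otimes v)=\nu\big(\alpha_P(f)(1\otimes v)\big)=\lambda^kf\iota(v),$$
which contradicts Lemma \ref{centre}.
\end{proof}

For the second criterion, let $P(t)$ be a magic matrix of size $N\geq4$ whose entries are matrices of Laurent polynomials in $t$, self-adjoint for $|t|=1$. We call $t$ \textbf{generic} if $|t|=1$ and $t$ is transcendental over the field generated by the coefficients.

Suppose that $P(1)=\bigoplus_\gamma P^\gamma$, and put $\alpha^\gamma=\alpha_{P^\gamma}$. Let $\partial^{\gamma\gamma'}$ be the $(\gamma,\gamma')$ block of the derivative of $\alpha_{P(t)}$ at $t=1$. It satisfies
$$\partial^{\gamma\gamma'}(xy)=\partial^{\gamma\gamma'}(x)\alpha^{\gamma'}(y)+\alpha^\gamma(x)\partial^{\gamma\gamma'}(y).$$

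\begin{proposition}\label{deform}
Suppose that no non-zero $f\in E_k$, $k\geq1$, is fixed by all the $P^\gamma$ and killed by all the $\partial^{\gamma\gamma'}$ with $\gamma\neq\gamma'$. Then $P(t)$ defines an inner faithful representation for generic $t$.
\end{proposition}

\begin{proof}
If $P(t)$ fixes a non-zero element of $E_k$ for some generic $t$, then the linear system $\alpha_{P(t)}(f(t))=f(t)\otimes1$ has a non-zero solution over $\C(t)$. We may take it polynomial, with $f=f(1)\neq0$. Then $f$ is fixed by all the $P^\gamma$. Differentiating at $t=1$ and taking off-diagonal blocks gives $\partial^{\gamma\gamma'}f=0$. So no such element exists for $k\geq 1$, and Proposition \ref{crit} applies.
\end{proof}

\section{Prime orders}

In this section we apply Theorem \ref{finite} to Hadamard matrices. The case $s=-1$ of (1) below, and the instances of (2) listed in the introduction, are due to Bisch and Nicoar\u a \cite{bn1,bn2}. Their proof is different, and uses rotation and annular multiplicities.

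\begin{theorem}\label{congr}
Let $H$ be a complex Hadamard matrix of order $N\geq6$ with entries in $\OO^\times$, where $\OO,\pp,\kappa$ are as in Theorem \ref{finite}. Assume that one of the following conditions holds.
\begin{enumerate}
\item The reduction of $H$ is $J+(s-1)I$, with $s\in\kappa\setminus\{0,1\}$.
\item We have $H\equiv J\pmod\varpi$ for some $\varpi\in\pp$ with $\varpi^2/N\in\OO^\times$.
\end{enumerate}
Then $H$ is inner faithful.
\end{theorem}

\begin{proof}
Put $\xi_{ij}=H_i/H_j$ and $(x,y)=N^{-1}\sum_bx_by_b$, so that $P_{ij}v=(\xi_{ji},v)\xi_{ij}$. It is enough to find a lattice $\Lambda$ containing the $\xi_{ij}$ on which this form is integral, and a linear map $\iota$ on $\Lambda/\pp\Lambda$ such that
$$\iota(\one)=0,\qquad \iota(\xi_{ij})=e_i-\tau e_j\quad(i\neq j)$$
for some $\tau\in\kappa^\times$. Indeed $\Lambda$ is then stable, and the image of $\iota$ contains all $e_i-e_j$. Writing $v=\sum_ic_i\xi_{ij}$, we get
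$$\sum_i\iota(P_{ij}v)e_i=\sum_{i\neq j}c_i(e_i-\tau e_j)e_i=-\tau e_j\sum_{i\neq j}c_ie_i=-\tau e_j\iota(v),$$
which is \eqref{inner}.

(1) Orthogonality of the rows gives $N=-(s-1)^2/s\neq0$ in $\kappa$. Take $\Lambda=\OO^N$ and $\iota(x)=(s-1)^{-1}\sum_bx_be_b$. Then $\iota(\xi_{ij})=e_i-s^{-1}e_j$.

(2) Take
$$\Lambda=\Big\{x\in\OO\one+\varpi\OO^N\ :\ \sum_bx_b\in N\OO\Big\}.$$
This lattice contains the $\xi_{ij}$. If $x=c\one+\varpi x'\in\Lambda$, then $\varpi\sum_bx'_b\in N\OO$, and it follows that the form is integral on $\Lambda$. Put
$$\iota(x)=-\sum_l\,(H_l-\one,\ x-x_1\one)\,e_l\pmod\pp.$$
The coefficients are integral since both arguments are divisible by $\varpi$, and $\iota(\one)=0$.

Let $x=\xi_{ij}$ with $i\neq j$. As $\sum_le_l=0$, we may replace $H_l-\one$ by $H_l-H_i$, and then by $\xi_{li}-\one$, which is congruent to it modulo $\varpi^2$. We may also replace $x_1$ by $1$, since $x_1-1\in\pp$ and $(\xi_{li}-\one,\one)\in\Z$. Finally
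$$(\xi_{li}-\one,\ \xi_{ij}-\one)=[l=j]-[l=i]+1,$$
so $\iota(\xi_{ij})=e_i-e_j$.
\end{proof}

We call $H$ \textbf{non-real} if some cross ratio $H_{ib}H_{jc}/(H_{ic}H_{jb})$ is not real.

\begin{corollary}\label{base}
If $N\geq7$ is prime, or $N\in\{6,9,10,15,25\}$, there is a non-real inner faithful Hadamard matrix of order $N$.
\end{corollary}

\begin{proof}
We use three classical families; for the first two see Bj\"orck \cite{bj}.

(a) Let $N\equiv3\pmod4$ be a prime $\geq7$, or let $N=15$. Let $M$ be the incidence matrix of a symmetric $(N,\frac{N-1}2,\frac{N-3}4)$ design, given by the quadratic residues or by the planes of $\mathbb P^3(\mathbb F_2)$. Two distinct rows of $H=J+(t-1)M$, $|t|=1$, have inner product $N+\frac{N+1}4(t+t^{-1}-2)$. This vanishes for a non-real $t$ with
$$(t-1)^2/t=-4N/(N+1).$$
At a prime dividing $N$ the number $t$ is a unit, and (2) holds with $\varpi=t-1$. Moreover $t$ is a cross ratio.

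(b) Let $N\equiv1\pmod4$ be a prime power $\geq9$. Let $C=(\chi(x-y))$, where $\chi$ is the quadratic character of $\mathbb F_N$. Then $C$ is symmetric, $CJ=0$ and $C^2=NI-J$. Let $|t|=1$ and $c=\operatorname{Re}t=1/(1+\sqrt N)$, and put
$$H=(t^{\chi(x-y)})=(1-c)I+cJ+i(\operatorname{Im}t)\,C.$$
The off-diagonal entries of $HH^*$ equal $(N-1)c^2+2c-1=0$, and $t^{\pm1}$ is a cross ratio. The algebraic integer $2+\sqrt N$ is not a unit, and divides the odd number $N-4$. At a prime dividing it we have $t+t^{-1}\equiv-2$, so $t\equiv-1$. Thus $-H$ satisfies (1) with $s=-1$.

(c) For $N=6,10$, let $C$ be Paley's symmetric conference matrix and $H=C+iI$. Then (2) holds with $\varpi=1+i$, and $\pm i$ is a cross ratio. This example is in \cite{bn2}.
\end{proof}

\section{Dihedral gradings}

The order $8$ needs a separate argument. We use two known results: the inclusion $S_4\subset S_4^+$ is maximal \cite{bb4}, and for $n\geq5$ a vector that is invariant under $S_n$ and $S_{n-1}^+$ is invariant under $S_n^+$ \cite{bcf}.

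Let $\sigma\in S_N$ be an involution. For each of its $2$-cycles $c=(x\,y)$ put $p_c=e_x-e_y$ and $z_c=e_x+e_y$. The relations $e_x^2=e_y^2=0$ become $p_c^2+z_c^2=p_cz_c+z_cp_c=0$. Hence $E$ is graded by the free product of groups $\langle g_c\rangle\simeq\Z_2$, where $p_c$ has degree $g_c$, and the $z_c$ and the remaining $e_x$ have trivial degree. We call this the \textbf{$\sigma$-grading}. It is induced by a Hopf algebra map from $A_s(N)$ onto the group algebra.

\begin{lemma}\label{gen}
Let $N\geq4$ and $k\geq1$. If $f\in E_k$ is invariant under $S_N$ and has trivial degree for the $(12)(34)$-grading, then $f=0$.
\end{lemma}

\begin{proof}
The quantum subgroup of $S_4^+$ generated by $S_4$ and the dual of $\Z_2*\Z_2$ is not classical, so it is $S_4^+$. Thus $f$ is invariant under $S_4^+$, and by induction under $S_N^+$. But $E_k$ is simple and non-trivial.
\end{proof}

As a first application, we find the least possible dimension of an inner faithful representation. For the quotient $A_h(2)$ of $A_s(4)$, compare \cite{bb}, Theorem 9.3.

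\begin{theorem}\label{two}
For every $N\geq4$ there is an inner faithful $*$-representation $A_s(N)\to M_2(\C)$, and there is none of dimension $1$.
\end{theorem}

\begin{proof}
Let $\phi:\Z_2*\Z_2\to \mathrm O(2)$ send the generators to two reflections whose product has infinite order. Then $\phi(g)$ is not scalar for $g\neq1$. Through the $(12)(34)$-grading, $\phi$ defines a magic matrix $W$ with $\alpha_W(f)=\sum_gf_g\otimes\phi(g)$. Let $P=\rho W$, where $\rho$ is the matrix of the cycle $(1\,2\cdots N)$.

If $f$ is fixed by $P$, then $\sum_gf_g\otimes\phi(g)=\rho^{-1}f\otimes1$. Hence $f$ has trivial degree, and $\rho f=f$. In particular $f$ is invariant under $(12)$, and so under $S_N$. Lemma \ref{gen} and Proposition \ref{crit} give the first assertion. The second holds because $A_s(N)$ is noncommutative (\cite{bb}, Proposition 2.13).
\end{proof}

For $x,y\in\Z_2^3$, with coordinates in $\{0,1\}$ and subscripts modulo $3$, put
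$$\varepsilon_r(x)=x_{r+1}(1-x_{r+2}),\qquad H(t)_{xy}=\prod_{r=1}^3\big((-1)^{x_r}t^{\varepsilon_r(x)}\big)^{y_r}.$$
The rows are product vectors, arranged like the three-party product basis of \cite{ben}. For $x\neq x'$ there is an $r$ with $x_r\neq x'_r$ and $\varepsilon_r(x)=\varepsilon_r(x')$, as one checks according to the number of differing coordinates. So $H(t)$ is Hadamard for $|t|=1$. It has $t$ as a cross ratio.

\begin{proposition}\label{eight}
For generic $t$, the matrix $H(t)$ of order $8$ is inner faithful.
\end{proposition}

\begin{proof}
For an involution $\sigma$ and a $\sigma$-invariant function $a$, define a skew derivation of $E$ by
$$\partial_{\sigma,a}(e_x)=a(x)(e_{\sigma x}-e_x),\qquad \partial_{\sigma,a}(vw)=\partial_{\sigma,a}(v)\sigma(w)+v\,\partial_{\sigma,a}(w).$$
On the component of degree $g_{c_1}\cdots g_{c_l}$ of the $\sigma$-grading, it acts as the scalar
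\begin{equation}\label{scalar}
-2\sum_s(-1)^{l-s}a(c_s).
\end{equation}

We apply Proposition \ref{deform}. At $t=1$ the magic matrix is the direct sum of the translations by $\gamma\in\Z_2^3$. Let $\sigma_r$ be the translation by the $r$-th basis vector, and let $\gamma_r=0$. Differentiating
$$P(t)_{xx'}=\bigotimes_r\pr\big(1,\ (-1)^{x_r+x'_r}t^{\varepsilon_r(x)-\varepsilon_r(x')}\big),$$
we find that $\partial^{\gamma,\gamma+\sigma_r}=-\frac12\,\gamma\circ\partial_{\sigma_r,a}$, with $a(x)=\varepsilon_r(x+\gamma)-\varepsilon_r(x)$.

Let $f$ be fixed by the translations and killed by these maps. The function $\varepsilon_r$ is the indicator of one $2$-cycle of $\sigma_r$, and $\partial_{\sigma_r,1}=\sigma_r-\mathrm{id}$. Hence $\partial_{\sigma_r,a}f=0$ for every $\sigma_r$-invariant $a$. By \eqref{scalar}, each $g_c$ occurs an even number of times in the degree of each component of $f$. Thus $f$ is invariant under the transpositions along all the edges of the cube, and so under $S_8$. By conjugation, $\partial_{\sigma,a}f=0$ for every fixed-point-free involution $\sigma$ and every $\sigma$-invariant $a$.

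Now number the points from $1$ to $8$, and take
\begin{align*}
\sigma&=(13)(24)(56)(78),&a&=(1,-1,1,-1,0,0,0,0),\\
\sigma'&=(14)(23)(56)(78),&a'&=(1,-1,-1,1,0,0,0,0).
\end{align*}
Put $\partial=\partial_{\sigma,a}$ and $\partial'=\partial_{\sigma',a'}$. We have $\sigma\sigma'=\sigma'\sigma$, $\sigma'\partial=-\partial\sigma'$ and $\sigma\partial'=-\partial'\sigma$. Hence $\partial\partial'+\partial'\partial$ is a skew derivation for $\sigma\sigma'=(12)(34)$, and on the generators one finds
$$\partial\partial'+\partial'\partial=-2\,\partial_{(12)(34),\,aa'}.$$
As $aa'=(1,1,-1,-1,0,0,0,0)$, the scalar \eqref{scalar} is $\pm2l$ on a reduced word of length $l$. So $f$ has trivial degree for the $(12)(34)$-grading, and $f=0$ by Lemma \ref{gen}.
\end{proof}

\section{Composite orders}

In this section we pass from the order $n$ to the order $N=mn$. Tensor products and their Di\c t\u a deformations \cite{di} preserve a partition of the rows into blocks, so they are never inner faithful. We start from a special Di\c t\u a deformation that admits one further phase, of the commuting projection type considered in \cite{ni}. This phase destroys the blocks.

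\subsection{The construction}
Let $B$ be a non-real Hadamard matrix of order $n\geq6$, with rows $B_0,\ldots,B_{n-1}$. Up to equivalence we may assume that $B_0=\one$, and that $h=B_1$ has two entries with non-real ratio $\lambda=h(b')/h(b'')$.

Let $m\geq2$, and let $\zeta$ be a primitive $m$-th root of unity. For $i\in\Z_m$ put
$$r_i=[i=0],\qquad \beta_{ia}=B_a/B_{r_i},\qquad\varepsilon_{ia}=[a=r_i],$$
and define
$$H(t)_{(i,a),(j,b)}=\zeta^{ij}\,t^{\varepsilon_{ia}[j=0]}\,\beta_{ia}(b).$$
Each row is a tensor product of two vectors. Consider two distinct rows. If their values of $\varepsilon$ differ, then one second factor is $\one$ and the other is orthogonal to $\one$. If these values agree, then the first factors are orthogonal when $i\neq i'$, and the second factors are orthogonal when $i=i'$. So $H(t)$ is Hadamard for $|t|=1$.

\begin{theorem}\label{mult}
If $B$ is inner faithful, then $H(t)$ is inner faithful for generic $t$.
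\end{theorem}

We shall apply Proposition \ref{deform}. In the Fourier basis of $\C^m$ we have $P(1)=\bigoplus_{\gamma\in\Z_m}P^\gamma$, where
$$P^\gamma_{(i,a),(i',a')}=[i-i'=\gamma]\,\pr(\beta_{ia}/\beta_{i'a'})\in M_n(\C).$$
The derivative of $P(t)_{xx'}$ at $t=1$ is $(\varepsilon_x-\varepsilon_{x'})$ times the commutator of $e_{00}\otimes1$ with $P(1)_{xx'}$, where $e_{00}\in M_m(\C)$ is a matrix unit. Hence $\partial=m\,\partial^{01}$ is given by
\begin{equation}\label{der}
\partial(e_{x'})=\sum_xe_x\otimes(\varepsilon_x-\varepsilon_{x'})(P^1_{xx'}-P^0_{xx'}).
\end{equation}

Let $K=A_s(n)^{*m}$ be the quotient of $A_s(N)$ corresponding to block diagonal magic matrices, with blocks indexed by $i\in\Z_m$. The theorem follows from Lemmas \ref{step1} and \ref{step2} below.

\subsection{The undeformed matrix}

\begin{lemma}\label{step1}
If $f\in E(N)_k$ is fixed by $P^0$ and $P^1$, then $f$ is $K$-coinvariant.
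\end{lemma}

\begin{proof}
Lift $f$ to $V^{\otimes k}$ by a comodule section. For a word $\ii=(i_1,\ldots,i_k)$ in $\Z_m$, let $F_\ii(\mathbf a)$ be the coefficient of this lift at $((i_1,a_1),\ldots,(i_k,a_k))$. Put $\rho_{aa'}=\pr(B_a/B_{a'})$.

Being fixed by $P^0$ means that each $F_\ii$ is fixed by $\rho$. As $B$ is inner faithful, we can write
$$F_\ii=\sum_{p\text{ noncrossing}}y_p(\ii)\,\delta_p.$$
Let $D=\operatorname{diag}(h)$, $d(i)=[i=1]-[i=0]$ and $d_s=d(i_s)$. Let $\ii-1$ be the word $(i_s-1)_s$. Being fixed by $P^1$ means that
\begin{equation}\label{chain}
\sum_{\mathbf a'}F_{\ii-1}(\mathbf a')\prod_{s=1}^kD^{d_s}\rho_{a_sa'_s}D^{-d_s}=F_\ii(\mathbf a)\,1=\sum_{\mathbf a'}F_\ii(\mathbf a')\prod_{s=1}^k\rho_{a_sa'_s}.
\end{equation}

Consider the transform
$$\widehat F(b_0,\ldots,b_k)=\sum_{\mathbf a}F(\mathbf a)\prod_{s=1}^kB_{a_sb_s}/B_{a_sb_{s-1}}.$$
Removing interval blocks one at a time gives
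$$\widehat{\delta_p}=n^{|p|}\,[b_0=b_k]\,\delta_{p^c}(b_1,\ldots,b_k).$$
Here $p^c$ is the Kreweras complement of $p$, a noncrossing partition of the $k$ cyclic gaps, where the gap $s$ follows the position $s$. For fixed $b_0$, the functions $\mathbf a\mapsto\prod_sB_{a_sb_{s-1}}/B_{a_sb_s}$ form an orthogonal basis. Comparing matrix entries in \eqref{chain}, we therefore obtain
\begin{equation}\label{phase}
\widehat F_\ii(\mathbf b)=\widehat F_{\ii-1}(\mathbf b)\prod_{s=1}^kh(b_s)^{c_s},\qquad c_s=d_{s+1}-d_s,\quad d_{k+1}=d_1.
\end{equation}

Call a set $S$ of gaps \textsl{balanced} if $\prod_{s\in S}\lambda^{c_s}=1$. Let $\mathbf b$ be a word in which $b''$ does not occur, and in which $b'$ occurs exactly on $S$. Replacing $b'$ by $b''$ does not change the two transforms in \eqref{phase}. Hence $\widehat F_{\ii-1}(\mathbf b)=0$ if $S$ is not balanced.

We claim that if $y_p(\ii-1)\neq0$, then all the blocks of $p^c$ are balanced. If not, choose such a $p$ and an unbalanced block $S$ of $p^c$ with $|S|$ minimal. Evaluate $\widehat F_{\ii-1}$ on the words $\mathbf b$ just described. A partition $q$ contributes only if $S$ is a union of blocks of $q^c$, and by minimality $S$ must then be a single block. We obtain a non-trivial linear relation between distinct noncrossing partitions of the complement of $S$, on $n-2\geq4$ letters. This contradicts (F1), and proves the claim.

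Let $y_p(\ii-1)\neq0$, and let $s<s'$ lie in the same block of $p$. The gaps $s,\ldots,s'-1$ form a union of blocks of $p^c$, so $\lambda^{d_{s'}-d_s}=1$. Since $|d_{s'}-d_s|\leq2$ and $\lambda$ is not real, $d_s=d_{s'}$.

Thus $d_s$ is constant on the blocks of every $p$ occurring in $F_{\ii-1}$. Removing interval blocks again, we see that the left side of \eqref{chain} equals $F_{\ii-1}(\mathbf a)1$. Hence $y_p(\ii)=y_p(\ii-1)$ for all $p$ and $\ii$. So if $y_p(\ii)\neq0$, then $d(i_s+j)$ is constant on the blocks of $p$ for every $j\in\Z_m$. This forces $i_s$ to be constant on these blocks.

The lift of $f$ is therefore a combination of noncrossing partitions in which each block carries a label $i\in\Z_m$. Such tensors are $K$-coinvariant.
\end{proof}

\subsection{A filtration}
Put $z_i=\sum_ae_{ia}$ and $e'_{ia}=e_{ia}-z_i/n$. Let $X_i$ be the span of the $e'_{ia}$, and let $Z\subset E(N)_1$ be the span of the $z_i$, of dimension $m-1$. We filter $E(N)$ by giving weight $1$ to the $X_i$ and weight $0$ to $Z$. This filtration is preserved by $K$, $\alpha^0$ and $\alpha^1$.

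\begin{lemma}\label{gr}
The associated graded algebra is the free product
$$R=E^{(0)}*\cdots*E^{(m-1)}*T(Z),$$
where $E^{(i)}\simeq E(n)$ is generated by $X_i$, and $T(Z)$ is the tensor algebra.
\end{lemma}

\begin{proof}
In the associated graded algebra we have $(e'_{ia})^2=0$ and $\sum_ae'_{ia}=0$, so it is a quotient of $R$. By \eqref{hilb}, the inverse of the Hilbert series of $R$ is
$$m\,h_n(x)^{-1}+\big(1-(m-1)x\big)-m=h_{mn}(x)^{-1}.$$
Hence the quotient map is bijective.
\end{proof}

From \eqref{der} and $\beta_{ir_i}=\one$ we get $\partial(z_i)=\theta_{i+1}-\theta_i$, where
$$\theta_i=\sum_{a\neq r_i}(e_{ir_i}-e_{ia})\otimes\pr(\beta_{ia})\ \in\ X_i\otimes M_n(\C).$$
So $\partial$ raises the weight by at most $1$. It induces a skew derivation $\partial^+$ of $R$ that vanishes on the $X_i$, and is given on $Z$ by
$$\partial^+(z)=\sum_i\psi_i(z)\theta_i,\qquad\psi_i\Big(\sum_j\varphi_jz_j\Big)=\varphi_{i-1}-\varphi_i.$$
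Note that any $m-1$ of the forms $\psi_i$ are a basis of $Z^*$.

A \textbf{type} is a word $T$ in the alphabet $\Z_m\cup\{\bullet\}$. We have $R=\bigoplus_TR_T$, where $R_T$ is the tensor product of one copy of $Z$ for each $\bullet$ and of $E^{(i)}_l$ for each maximal run $i^l$. If $w$ is a type with no $\bullet$, then $R_w$ is a simple $K$-comodule, and different $w$ give non-isomorphic comodules. This follows from Proposition \ref{crit} and Wang's description of the simple comodules of a free product \cite{wa}.

We realize $Z$ inside $V$, and $E^{(i)}_l$ inside $X_i^{\otimes l}$, as the orthogonal complements of the relations. Then $R_T\subset V^{\otimes|T|}$, and the product of $R$ is concatenation followed by orthogonal projection on each run.

\subsection{The first order term}
We need two observations. First, let $P$ be a magic matrix of projections, and put $P_{\mathbf{xy}}=P_{x_1y_1}\cdots P_{x_ly_l}$. Then
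\begin{equation}\label{biu}
\sum_{\mathbf x}P_{\mathbf{xy}}^*P_{\mathbf{xy}'}=\sum_{\mathbf x}P_{\mathbf{xy}'}P_{\mathbf{xy}}^*=[\mathbf y=\mathbf y']\,1,
\end{equation}
and the same holds for the transposed magic matrix.

Second, let $F,F'\in V^{\otimes k}$ be $K$-coinvariant, and let $I$ be an interval of positions. The partial trace $\varrho_I(F,F')$ of the operator $|F\rangle\langle F'|$ over the complement of $I$ is a $K$-comodule endomorphism of $V^{\otimes I}$. Indeed, cyclic rotation preserves coinvariants, so $F$ and $F'$ can be viewed as comodule maps with values in $V^{\otimes I}$.

\begin{lemma}\label{step2}
If $f\in E(N)_k$, $k\geq1$, is $K$-coinvariant and $\partial f=0$, then $f=0$.
\end{lemma}

\begin{proof}
Suppose that $f\neq0$. Its leading term is a non-zero coinvariant $F=\sum_TF_T\in R$ with $\partial^+F=0$. Each $F_T$ is coinvariant. All the types that occur have the same number $r$ of symbols $\bullet$, and $r\geq1$ because the $R_w$ are simple and non-trivial.

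\smallskip
\textsl{Choice of a component.}
Choose $T$ with $F_T\neq0$ whose positions $s_1<\cdots<s_r$ of $\bullet$ are lexicographically minimal, and put $s=s_r$. Choose $i\in\Z_m$ such that applying $\psi_i$ to $F_T$ in position $s$ gives a non-zero tensor $G$, and such that
\begin{equation}\label{choice}
i\neq T_{s+1}\quad\text{if } s<k.
\end{equation}
This is possible because any $m-1$ of the $\psi_i$ span $Z^*$. Consider the type
$$O=T_1\cdots T_{s-1}\ i\ (T_{s+1}+1)\cdots(T_k+1).$$
The types contributing to the $O$-component of $\partial^+F$ are of the form
$$T^{s'}=O_1\cdots O_{s'-1}\bullet(O_{s'+1}-1)\cdots(O_k-1)$$
with $s'\geq s$. Indeed, a type obtained by adding a $\bullet$ to $s_1,\ldots,s_{r-1}$ at a position $s'<s$ does not occur in $F$, by minimality. Note that $T^s=T$.

Let $Y_{s'}\in V^{\otimes k}\otimes M_n(\C)$ be obtained from $F_{T^{s'}}$ as follows. We apply $\alpha^0$ to the left of $s'$, the map $z\mapsto\psi_{O_{s'}}(z)\theta_{O_{s'}}$ at $s'$, and $\alpha^1$ to the right of $s'$, and we multiply the matrix coefficients in order. If $Q$ is the orthogonal projection onto $R_O$, then $Q\sum_{s'\geq s}Y_{s'}=0$. Putting $Y=QY_s$ and using the Hilbert--Schmidt inner product on $M_n(\C)$, we get
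\begin{equation}\label{gram}
\|Y\|^2+\sum_{s'>s}\langle Y_{s'},Y\rangle=0.
\end{equation}

Let $I_0=[s-l,s+l']$ be the maximal run of $O$ through $s$. The other runs of $O$ come from runs of $T$, so in forming $Y$ it suffices to project on $I_0$. Let $I$ be the smallest interval containing $I_0$ and $s'$. Outside $I$, the elements $Y_{s'}$ and $Y$ are obtained by the same operations, namely $\alpha^0$ on the left and $\alpha^1$ on the right. By \eqref{biu} and the cyclicity of the trace, these cancel in the inner product. Hence
\begin{equation}\label{local}
\langle Y_{s'},Y\rangle=\Tr\big(M\,\varrho_I(F_T,F_{T^{s'}})\big)
\end{equation}
for some operator $M$ on $V^{\otimes I}$.

\smallskip
\textsl{The cross terms vanish.}
Let $s'>s$. On $I$ the type $T$ reads $i^l\bullet T_{s+1}\cdots$, with no other $\bullet$. By \eqref{choice}, deleting the $\bullet$ does not join two equal letters. So the range of $\varrho_I(F_T,F_{T^{s'}})$ lies in the isotypic component of the simple comodule $R_w$, where $w=i^l\,T_{s+1}\cdots$.

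On $I$ the type $T^{s'}$ begins with $i^{l+1}$. Its only $\bullet$ there is either at the end of $I$, or between the distinct letters $i$ and $i-1$. So the range of the adjoint operator lies in the isotypic component of a simple comodule $R_{w'}$, where $w'$ begins with $i^{l+1}$.

By \eqref{choice} we have $w\neq w'$. The comodule map $\varrho_I(F_T,F_{T^{s'}})$ is therefore zero, and so is \eqref{local}.

\smallskip
\textsl{The diagonal term does not vanish.}
For $s'=s$ we have $I=I_0$. The tensor $G$ is coinvariant, and its factors in $I_0\setminus\{s\}$ lie in the simple comodule $E^{(i)}_l\otimes E^{(i-1)}_{l'}$. By Schur's lemma, the corresponding partial trace of $|G\rangle\langle G|$ is a positive multiple of the identity of this comodule. The cancellation above then shows that $\|Y\|$ is a positive multiple of the Hilbert--Schmidt norm of the map
$$E^{(i)}_l\otimes E^{(i-1)}_{l'}\longrightarrow E^{(i)}_{l+1+l'}\otimes M_n(\C),\qquad x\otimes y\longmapsto\alpha^0(x)\,\theta_i\,\alpha^1(y).$$

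Suppose that this map is zero. By \eqref{biu} for the transposed matrices, the elements $(1\otimes A)\alpha^0(x)$ with $A\in M_n(\C)$ span $E^{(i)}_l\otimes M_n(\C)$. Likewise the elements $\alpha^1(y)(1\otimes A)$ span $E^{(i)}_{l'}\otimes M_n(\C)$. Hence $E^{(i)}_l\,\theta_i\,E^{(i)}_{l'}=0$. The projections $\pr(\beta_{ia})$ are linearly independent and the differences $e_{ir_i}-e_{ia}$ span $X_i$, so $E^{(i)}_{l+1+l'}=0$. This is false by Proposition \ref{crit}.

Thus $Y\neq0$, which contradicts \eqref{gram}.
\end{proof}

This completes the proof of Theorem \ref{mult}.

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N\geq6$, and let $n$ be its smallest divisor $\geq6$. Then $n$ is a prime $\geq7$, or $n\in\{6,8,9,10,15,25\}$. By Corollary \ref{base} and Proposition \ref{eight} there is a non-real inner faithful Hadamard matrix of order $n$. If $N>n$, we apply Theorem \ref{mult} with $m=N/n$.

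Conversely, let $N\in\{3,4,5\}$. Permuting rows or columns, or multiplying them by phases, does not affect inner faithfulness. By \cite{ha}, up to these operations $H$ is the Fourier matrix of order $3$ or $5$, or has the rows
$$(1,1,1,1),\quad(1,1,-1,-1),\quad(1,-1,q,-q),\quad(1,-1,-q,q).$$
In each case there is a permutation $\sigma\neq1$ with $H_{\sigma i}/H_{\sigma j}=H_i/H_j$ for all $i,j$, namely a cyclic shift or $(12)(34)$. Its matrix commutes with the magic matrix of $H$, but does not lie in $\End_{A_s(N)}(V)=\C I+\C J$. By Corollary 8.3 of \cite{bb}, $H$ is not inner faithful.
\end{proof}

By the correspondence recalled in the introduction, we obtain the following result.

\begin{corollary}
For every integer $N\geq6$ there is a spin model subfactor of index $N$ with Temperley--Lieb standard invariant.
\end{corollary}

Let $\mathcal X_N$ be the space of $N\times N$ magic matrices of rank one projections in $M_N(\C)$. The universal flat model of \cite{bne} is the tautological representation $A_s(N)\to M_N(C(\mathcal X_N))$.

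\begin{corollary}
The universal flat model is inner faithful for every $N$.
\end{corollary}

\begin{proof}
For $N\leq5$ this is in \cite{bcf}. For $N\geq6$, its kernel is contained in that of $\pi_H$ for every Hadamard matrix $H$ of order $N$, and Theorem \ref{main} applies.
\end{proof}

Of the four cases $6\leq N\leq9$ left open in \cite{bcf}, the cases $N=6,7,9$ can also be deduced from the criteria of \cite{bn2}. Finally, we note that our results do not classify the inner faithful Hadamard matrices of a given order, and do not decide whether $S_N\subset S_N^+$ is maximal for $N\geq6$.

\end{document}
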